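\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}

\title{Dynamics of many rigid bodies in a two-dimensional ideal fluid\\ and convergence to the Vlasov--Euler system}
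\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ rigid bodies of size $\eps$ and of arbitrary smooth shape, moving under the pressure of a planar perfect fluid. Each body has mass $1/N$ and circulation $1/N$. The fluid is either irrotational or carries $N$ identical point vortices. The initial data are independent and random, and the evolution is deterministic.

Our main result identifies the limit as $N\to\infty$ with $N^2\eps\to0$. On any bounded time interval, with probability tending to one, no collision occurs and the system converges to the kinetic Vlasov--Euler model for sprays of Moussa and Sueur. The fluctuations around the limit are Gaussian. Small-body limits in a perfect fluid were known for a fixed number of bodies. The spray model had been derived only from point particles, either with a regularized kernel or in the monokinetic regime.

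The central estimate says that, outside an event of small probability, the joint law of all the particles stays below a fixed multiple of the tensorized limit law. It controls close encounters at the scale of the bodies, and so rules out collisions.
\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

\subsection{The fluid-solid system}

We study $N$ identical solids in a perfect incompressible fluid of density $1$, which fills the rest of the plane. Their shape $\cS$ is the closure of any bounded, smooth, simply connected domain; a disc is allowed. It carries a mass distribution with center $0$ and radius of gyration $1$. The $i$-th solid and its velocity field are
\[
\cS_i(t)=h_i(t)+\eps\Rot(\vartheta_i(t))\cS,\qquad u_{\cS,i}=h_i'+\vartheta_i'(x-h_i)^\perp ,
\]
where $\Rot(\vartheta)$ is the rotation of angle $\vartheta$ and $x^\perp=(-x_2,x_1)$. We write $\cF(t)$ for the complement of the solids and $n$ for the unit normal pointing out of $\cF(t)$. We set
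\[
G(x)=\frac1{2\pi}\log|x|,\qquad K(x)=\nabla^\perp G(x)=\frac{x^\perp}{2\pi|x|^2}.
\]

\paragraph{Dynamics of the fluid.}
Fix $c\in\R$. The fluid vorticity consists of $N$ point vortices $y_1,\dots,y_N$ of strength $c/N$. When $c=0$ the fluid is irrotational and the $y_k$ are passive markers. The velocity $u_N$ vanishes at infinity and satisfies
\begin{equation}\label{divcurl}
\div u_N=0,\quad \curl u_N=\frac cN\sum_k\delta_{y_k}\ \text{ in }\cF(t),\qquad
u_N\cdot n=u_{\cS,i}\cdot n\ \text{ on }\partial\cS_i,\qquad \oint_{\partial\cS_i}u_N\cdot dx=\frac1N ,
\end{equation}
with the counterclockwise orientation. The Euler equation and Kirchhoff's rule read
\begin{equation}\label{euler}
\partial_tu_N+(u_N\cdot\nabla)u_N+\nabla\pi_N=0\ \text{ in }\cF(t)\setminus\{y_1,\dots,y_N\},\qquad
y_k'=\lim_{x\to y_k}\Big(u_N(x)-\frac cNK(x-y_k)\Big).
\end{equation}
Since all circulations are constant, the first equation defines a single-valued pressure $\pi_N$, up to a function of time.

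\paragraph{Dynamics of the solids.}
Each solid has mass $1/N$, hence moment of inertia $\eps^2/N$, and obeys Newton's laws:
\begin{equation}\label{newton}
\frac1Nh_i''=\int_{\partial\cS_i}\pi_N\,n\,ds,\qquad
\frac{\eps^2}N\vartheta_i''=\int_{\partial\cS_i}\pi_N\,(x-h_i)^\perp\cdot n\,ds .
\end{equation}
That the total mass and the total circulation of the solids both equal $1$ is a choice of units.

\paragraph{Cauchy problem.}
System \eqref{divcurl}--\eqref{newton} is a smooth ordinary differential equation as long as the solids and the vortices are pairwise disjoint; see Section~\ref{Sec:NF}. We denote the lifespan of its maximal solution by $T_N$. We set $T_N=0$ if two of these objects meet initially.

\subsection{The problem of many small solids}

For a fixed number of solids in a bounded cavity, Glass and Sueur \cite{GS} proved that shrinking solids of fixed mass become massive point vortices, driven by a Kutta--Joukowski force. Light ones become ordinary point vortices, like the $y_k$ above. If the number of these particles then tends to infinity, one formally obtains the spray model of Moussa and Sueur \cite{MS}:
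\begin{equation}\label{VE}
\left\{\begin{aligned}
&\partial_tf+\xi\cdot\nabla_xf+(\xi-u)^\perp\cdot\nabla_\xi f=0,\\
&\partial_t\omega+u\cdot\nabla\omega=0,\\
&u=K*(\rho+\omega),\qquad \rho=\textstyle\int f\,d\xi .
\end{aligned}\right.
\end{equation}
Here $f(t,x,\xi)$ is the density of solids at position $x$ with velocity $\xi$, and $\omega$ is the vorticity of the fluid. The question is whether \eqref{VE} follows from \eqref{divcurl}--\eqref{newton}. We let $N\to\infty$ and $\eps=\eps_N\to0$ together, assuming that
\begin{equation}\label{scaling}
N^2\eps\longrightarrow0 .
\end{equation}

\paragraph{Initial conditions.}
A probability density $f_0$ on $\R^d$ is said to be \emph{of Gaussian type} if it is positive and $C^2$, if $\nabla^2\log f_0$ is bounded, and if $f_0(z)\leq Ce^{-|z|^2/C}$ for some $C$. We fix two such densities, $f_0$ on $\R^4$ and $g_0$ on $\R^2$. At time $0$ we take the following variables all independent:
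\begin{itemize}
\item[--] $(h_i,h_i')$ has law $f_0$ and $y_i$ has law $g_0$;
\item[--] $\vartheta_i$ is uniform on the circle and $\eps\vartheta_i'$ is a standard Gaussian.
\end{itemize}
Thus the rotational and translational energies are comparable. Probability and expectation are denoted by $\bP$ and $\bE$.

Let $(f,\omega)$ be the global solution of \eqref{VE} with data $(f_0,cg_0)$; see Lemma~\ref{Lem:limit}. Then $\omega=cg$, where $g$ is the density $g_0$ transported by $u$. We put
\[
F_t=f(t)\otimes g(t),\qquad Z_i=(h_i,h_i',y_i),\qquad
f_N=\frac1N\sum_i\delta_{(h_i,h_i')},\qquad g_N=\frac1N\sum_i\delta_{y_i}.
\]

\subsection{Main results}

We extend $u_N$ by $u_{\cS,i}$ inside $\cS_i$, and we set $u_N=0$ and $Z_i=0$ for $t\geq T_N$. The Wasserstein distance of order one is denoted by $\mathcal W_1$. The assumptions above are in force in the three statements.

\begin{Theorem}\label{Th1}
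For every $T>0$ we have $\bP(T_N>T)\to1$. Moreover, for every $p\in[1,2)$ and every ball $\mathcal B$,
\[
\sup_{t\leq T}\Big(\mathcal W_1(f_N,f)+\mathcal W_1(g_N,g)+\|u_N-u\|_{L^p(\mathcal B)}\Big)\longrightarrow0\quad\text{in probability.}
\]
\end{Theorem}

The second result bounds the joint law of all the particles.

\begin{Theorem}\label{Th2}
For all $T,\delta>0$ there are a constant $C$ and events $\mathcal E_N\subset\{T_N>T\}$ such that, for $N$ large, $\bP(\mathcal E_N)\geq1-\delta$ and
\begin{equation}\label{domination}
\bP\big(\mathcal E_N\cap\{(Z_1,\dots,Z_N)(t)\in\mathcal A\}\big)\leq C\int_{\mathcal A}F_t^{\otimes N}
\end{equation}
for all $t\leq T$ and all Borel sets $\mathcal A\subset\R^{6N}$. In particular, for fixed $k$ and $t$, the law of $(Z_1,\dots,Z_k)(t)$ converges to $F_t^{\otimes k}$ in total variation.
\end{Theorem}

The constant in \eqref{domination} does not depend on $N$. Hence, at a given time, whatever is asymptotically almost sure for independent particles is so for the fluid-solid system.

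The third result identifies the fluctuations.

\begin{Theorem}\label{Th3}
Let $t\geq0$, $\phi\in C^1_b(\R^4)$ and $\psi\in C^1_b(\R^2)$. Then
\[
\sqrt N\big(\langle f_N(t)-f(t),\phi\rangle+\langle g_N(t)-g(t),\psi\rangle\big)
\]
converges in law to a centered Gaussian of variance $\operatorname{Var}_{f_0}\phi_0+\operatorname{Var}_{g_0}\psi_0$. Here $(\phi_s,\psi_s)_{s\leq t}$ equals $(\phi,\psi)$ at $s=t$ and solves the adjoint linearized system
\begin{equation}\label{dual}
\begin{gathered}
\partial_s\phi_s+\xi\cdot\nabla_x\phi_s+(\xi-u)^\perp\cdot\nabla_\xi\phi_s=-\Xi_s(x),\qquad
\partial_s\psi_s+u\cdot\nabla\psi_s=-c\,\Xi_s,\\
\Xi_s(p)=\int K(y-p)\cdot\nabla\psi_s\,g\,dy-\int K(x-p)^\perp\cdot\nabla_\xi\phi_s\,f\,dx\,d\xi .
\end{gathered}
\end{equation}
\end{Theorem}

\paragraph{On the size of the solids.}
Two independent particles of size $\eps$, with relative velocity of order one, meet during a unit of time with probability of order $\eps$. So \eqref{scaling} is the range in which one expects no collision at all, and \eqref{divcurl}--\eqref{newton} contains no rule for continuing past a collision. This count is heuristic: we do not prove that collisions occur when \eqref{scaling} fails. Note that energy does not prevent them. For polynomially small $\eps$, the repulsion between two solids creates a barrier of order $N^{-2}\log N$, whereas each has a kinetic energy of order $N^{-1}$.

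\paragraph{On the vorticity.}
For $c=0$ the microscopic system is the classical Euler--Newton system with circulations. For $c\neq0$ we obtain the full coupling in \eqref{VE}, with $\omega$ of one sign, from a vorticity carried by point vortices. We do not treat a bounded microscopic vorticity as in \cite{GS}, because the proof uses a finite-dimensional Liouville theorem. Nor do we treat fluid vortices of both signs.

\paragraph{On the relationships with earlier results.}
The zero-radius limit was obtained for one body in \cite{GLS,GLS2,GMS}, and for a fixed number of bodies in \cite{GS}. The estimates of \cite{GS} require the bodies to stay at a fixed distance from each other and from the vorticity. Here the solids travel through the vortices, and distances as small as $N^{-2}$ have to be handled.

Starting from massive point vortices, Moussa and Sueur \cite{MS} derived \eqref{VE} with $K$ replaced by a bounded Lipschitz kernel. M\'enard \cite{Me} treated the true kernel and a bounded vorticity, for monokinetic solutions, by the modulated energy method of Serfaty and Duerinckx \cite{Sy}. To our knowledge, \eqref{VE} had not been derived from rigid bodies in any regime.

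When $c=0$, \eqref{VE} is the two-dimensional Vlasov--Poisson equation with a constant magnetic field. For Newtonian point particles, the mean-field limit was proved for weakly singular forces in \cite{HJ}, for square-integrable forces in \cite{BDJ}, and for the planar Coulomb force cut off at distance $N^{-2}$ in \cite{FP}. Duerinckx and Jabin \cite{DJ} recently treated the planar Coulomb force without cutoff by a duality method, and obtained Gaussian fluctuations. Nam and Nguyen \cite{NN} also cover some more singular potentials.

Our problem has two further features. First, convergence of marginals says nothing about a single close encounter among $N^2$ pairs, and one collision ends the solution. This is why we need \eqref{domination}. Second, the second-order particles are coupled through a singular kernel to first-order ones. At distance $1/N$ a solid changes the velocity of a vortex by a quantity of order one.

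\section{Preliminaries}

We fix $T>0$. Constants $C$ may depend on $\cS,c,f_0,g_0,T$ and on Lebesgue exponents. They do not depend on $N$, on $t\leq T$, or on the parameters $M,R,r$ introduced later. The integer $N$ is always large, depending on $M$ and $R$. We write $\langle z\rangle=(1+|z|^2)^{1/2}$. The letter $W$ denotes a polynomial weight, which may change from line to line in the same way as $C$.

\subsection{The limit system}

We group the $i$-th solid and the $i$-th vortex into one particle, with variable $\zeta=(z,y)=(x,\xi,y)\in\R^6$. Set
\begin{align*}
B(\zeta)&=\big(\xi,\ (\xi-u(x))^\perp,\ u(y)\big),\\
b(\zeta,\bar\zeta)&=\big(0,\ -K(x-\bar x)^\perp-cK(x-\bar y)^\perp,\ K(y-\bar x)+cK(y-\bar y)\big),\\
\tilde b(\zeta,\bar\zeta)&=b(\zeta,\bar\zeta)-\int b(\zeta,\cdot)\,F_t .
\end{align*}
These fields are divergence free in $\zeta$. Moreover $B=(\xi,\xi^\perp,0)+\int b(\zeta,\cdot)F_t$ and $\partial_tF+B\cdot\nabla F=0$.

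\begin{Lemma}\label{Lem:limit}
System \eqref{VE} has a global solution for which, on $[0,T]$, the functions $u,\nabla u,\nabla^2u,\partial_tu$ are bounded and continuous, and
\begin{equation}\label{gauss}
F_t\leq Ce^{-|\zeta|^2/C},\qquad |\nabla\log F_t|+|\nabla^2\log F_t|\leq C\langle\zeta\rangle .
\end{equation}
\end{Lemma}

\begin{proof}
We follow the classical argument of \cite{UO}. The estimates below are uniform when $K$ is mollified, which yields existence.

Let $m(t)=\int_0^t\|u\|_\infty$. Along a characteristic, $|\xi|$ varies by at most $m$. Hence $\|\rho\|_\infty\leq C(1+m)^2$, and
\[
m'\leq C\|\rho+\omega\|_{L^1}^{1/2}\|\rho+\omega\|_\infty^{1/2}\leq C(1+m).
\]
So $u$ is bounded and log-Lipschitz. The flow of $B$ and its inverse change $\langle\zeta\rangle$ by a bounded factor, and they are uniformly H\"older at distances less than $1$.

Since $F_0$ and its first two derivatives have Gaussian decay, $\rho$ and $g$ are H\"older. Schauder's estimates give $u\in C^{1,\gamma}$ for some $\gamma>0$. Then the flow, $\rho$ and $g$ are $C^{1,\gamma}$, so $u\in C^{2,\gamma}$. The inverse flow therefore has bounded first and second derivatives, and \eqref{gauss} follows by the chain rule. Finally $\partial_tu=-K*\div(\omega u+\int\xi f\,d\xi)$ is bounded.
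\end{proof}

Uniqueness for bounded $\rho$ and $\omega$ is proved in \cite{MS}. In the class of Lemma~\ref{Lem:limit} it also follows from Theorem~\ref{Th1}.

\subsection{Sums over independent particles}

In this subsection $\zeta_1,\dots,\zeta_N$ are independent with law $F_t$, and $\|\cdot\|_p$ is the $L^p$ norm for this law. For a function $\varphi$ of $k\leq3$ particles, $E_j\varphi$ is its integral against $F_t$ in the $j$-th variable, and $\Pi\varphi=\prod_{j\leq k}(I-E_j)\varphi$. For $k=2$ we set
\[
U[\varphi]=\frac1N\sum_{i\neq j}\Pi\varphi(\zeta_i,\zeta_j).
\]
This is unchanged when the two variables of $\varphi$ are exchanged. We also set
\[
\fK(\zeta,\bar\zeta)=1+|x-\bar x|^{-1}+|x-\bar y|^{-1}+|y-\bar x|^{-1}+|y-\bar y|^{-1}.
\]
Then $|\tilde b|\leq C\fK$, and $E_2\fK^p\leq C$ for $p<2$.

\begin{Lemma}\label{Lem:U}
\begin{itemize}
\item[(i)] For $1\leq p\leq2$, summing over distinct indices,
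\[
\Big\|\sum\Pi\varphi(\zeta_{i_1},\dots,\zeta_{i_k})\Big\|_p\leq CN^{k/p}\|\varphi\|_p .
\]
\item[(ii)] For any weight $W$, the kernel $W\fK$ defines an operator on $L^2(F_t)$ which is bounded uniformly in $t$.
\item[(iii)] Given $W$, there is $\theta_0>0$ with the following property. If $|\varphi|\leq W\fK$ and $\varphi\in L^2$, then $U[\varphi]$ converges in law to a variable whose Laplace transform on $[0,\theta_0]$ is at most $\exp\|\varphi\|_2^2$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) For $p=1$ this is the triangle inequality. For $p=2$, terms with different sets of indices are orthogonal. The Riesz--Thorin theorem gives the other cases.

(ii) Let $\phi\in L^2(F_t)$. By the Cauchy--Schwarz inequality and \eqref{gauss}, the marginals of $W|\phi|F_t$ in $x$ and in $y$ have norm at most $C\|\phi\|_2$ in $L^1\cap L^2(\R^2)$. Since $|x|^{-1}\in L^1+L^\infty$, Young's inequality concludes.

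(iii) We use the limit theorem for degenerate $U$-statistics \cite[\S5.5.2]{Se}. It states that $U[\varphi]$ converges in law to $\sum_n\mu_n(\mathcal G_n^2-1)$, where the $\mathcal G_n$ are independent standard Gaussians and the $\mu_n$ are the eigenvalues of the symmetric part of $\Pi\varphi$. We have $\sum\mu_n^2\leq\|\varphi\|_2^2$, and $|\mu_n|\leq C$ by (ii). Finally, for $|s|\leq1/4$, the mean of $e^{s(\mathcal G_n^2-1)}$ is $e^{-s}(1-2s)^{-1/2}\leq e^{2s^2}$.
\end{proof}

Throughout, $\chi:\R\to[0,1]$ is a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Brief description of the proof and organization of the paper}

In Section~\ref{Sec:NF} we replace the velocities of the solids by their impulses. In these variables the flow preserves Lebesgue measure. It differs from the dynamics of point particles by errors which are explicit down to distances slightly larger than $\eps$.

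In Section~\ref{Sec:APE} we follow along a trajectory an upper bound $L$ for the logarithm of the ratio between the true density and the tensorized one. While $L<M$, any expectation is at most $e^M$ times its value for independent particles. This excludes collisions up to that time.

It remains to bound $L$. As in the relative entropy method of Jabin and Wang \cite{JW}, its derivative is essentially a centered double sum $U[\varphi]$. Suppose that $\varphi$ were square integrable. Then $U[\varphi]$ would have exponential tails in the limit, so its values above $CM$ would remain unlikely even after the loss of $e^M$. Hence $L$ would need a fixed time to pass from $M/2$ to $M$, which is a form of Gronwall's inequality. For diffusions, limit theorems for $U$-statistics were applied to likelihood ratios by Sznitman \cite{Sz}, through Girsanov's formula.

Our kernel misses $L^2$ by a logarithm, and Section~\ref{Sec:Scales} splits it according to the distance.
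\begin{itemize}
\item[--] Distances above $e^{-40M}$ give a variance of order $M$, which is acceptable.
\item[--] Smaller distances contribute little after averaging in time, since the particles cross quickly. This effect is exploited in other forms in \cite{HJ,FP,DJ}.
\item[--] The averaging breaks down between a solid and a vortex at distance of order $1/N$. There the number of pairs is asymptotically Poissonian, and we recover exponential tails.
\end{itemize}
We bound $L$ in Section~\ref{Sec:L} and pass to the limit in Section~\ref{Sec:Limit}.

\section{Normal form}\label{Sec:NF}

The Hamiltonian structure of bodies interacting with point vortices is known; see \cite{We}, and \cite{GLMS} for the reduction to a differential equation in a cavity. We derive the form that we need, using Kelvin's impulses.

\subsection{Bound vorticity and impulses}

Write $\ell_i=h_i'$ and $s_i=\eps\vartheta_i'$. The extended velocity is $u_N=K*\Omega$, where
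\[
\Omega=\sum_i\nu_i+\frac cN\sum_k\delta_{y_k}.
\]
The measure $\nu_i$ has mass $1/N$, and is the sum of $2\vartheta_i'\one_{\cS_i}$ and of a smooth density on $\partial\cS_i$. These measures are determined by the conditions
\begin{equation}\label{bc}
G*\Omega-\varpi_i\ \text{ is constant on }\cS_i,\qquad \varpi_i(x):=-\ell_i^\perp\cdot(x-h_i)+\tfrac12\vartheta_i'|x-h_i|^2 .
\end{equation}
They depend smoothly on the positions and affinely on the velocities. Let $v_i=K*(\Omega-\nu_i)$. Let $\fm_i$ be the mass distribution of the $i$-th solid minus the Lebesgue measure on $\cS_i$. The impulses are
\[
P_i=\int u_{\cS,i}\,d\fm_i-\int(x-h_i)^\perp d\nu_i,\qquad
I_i=\int u_{\cS,i}\cdot(x-h_i)^\perp d\fm_i-\frac12\int|x-h_i|^2d\nu_i .
\]

\begin{Lemma}
Newton's laws \eqref{newton} are equivalent to
\begin{equation}\label{impulse}
P_i'=\frac1N\ell_i^\perp-\int v_i^\perp\,d\nu_i,\qquad I_i'=\ell_i\cdot P_i^\perp-\int v_i\cdot(x-h_i)\,d\nu_i .
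\end{equation}
\end{Lemma}

\begin{proof}
We work near a given time. Let $\phi\in C_c^\infty(\R^2)$ vanish near the vortices and the other solids, and coincide near $\cS_i$ with a linear function or with $|x-x_0|^2/2$. Then $\nabla^\perp\phi$ is a rigid field near $\cS_i$, so its gradient is antisymmetric there.

Test \eqref{euler} and \eqref{newton} against $\nabla^\perp\phi$ and add the results. The pressure cancels. Since $\int_{\R^2}u_N\cdot\nabla^\perp\phi=-\int\phi\,d\nu_i$, we find that \eqref{newton} is equivalent to
\[
\frac d{dt}\Big(\int u_{\cS,i}\cdot\nabla^\perp\phi\,d\fm_i-\int\phi\,d\nu_i\Big)=\int u_N\otimes u_N:\nabla\nabla^\perp\phi
\]
for all such $\phi$.

The last integrand vanishes near $\cS_i$. So the integral is unchanged when $\nu_i$ is mollified by a radial kernel with small support. After an integration by parts it equals $-\int(K*\nu_i+v_i)\cdot\nabla\phi\,d\nu_i$. The term with $K*\nu_i$ vanishes by symmetrization, because $K(x-\bar x)\cdot(\nabla\phi(x)-\nabla\phi(\bar x))=0$ near $\cS_i$. Removing the mollification, we are left with $-\int v_i\cdot\nabla\phi\,d\nu_i$.

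Linear functions give the first equation. The quadratic function, with $x_0$ equal to $h_i$ at the given time, gives the second one. There $\ell_i\cdot P_i^\perp$ comes from the motion of the center $h_i$ in the definition of $I_i$.
\end{proof}

We introduce the variables
\[
x_i=h_i,\quad\xi_i=NP_i,\quad a_i=NI_i/\eps,\quad\zeta_i=(x_i,\xi_i,y_i),\qquad
X=(\zeta_i,\vartheta_i,a_i)_{i\leq N}.
\]
The physical variables are $X^\flat=(Z_i,\vartheta_i,s_i)_{i\leq N}$. In double integrals against $\Omega$ we omit the self-interaction of each point vortex.

\begin{Lemma}\label{Lem:Liouville}
For fixed positions, $(\ell,s)\mapsto(\xi,a)$ is affine with matrix $\mathrm{Id}+N\mathcal M_a$, where $\mathcal M_a\geq0$ is the added inertia matrix in the variables $(\ell,s)$. The flow preserves Lebesgue measure in $X$. It conserves
\[
H=\mathcal T-\frac12\iint G(x-\bar x)\,d\Omega\,d\Omega,\qquad\text{where }\ \mathcal T=\frac12\sum_i\int|u_{\cS,i}|^2d\fm_i .
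\]
\end{Lemma}

\begin{proof}
Consider the following function of the positions and velocities:
\[
\mathcal L=\mathcal T+\frac12\iint G(x-\bar x)\,d\Omega\,d\Omega-\sum_i\int\varpi_i\,d\nu_i .
\]
By \eqref{bc}, the right-hand side is stationary under variations of $\nu_i$ which have mass zero and are supported in $\cS_i$. We may thus differentiate $\mathcal L$ with each $\nu_i$ frozen in the frame of its solid. This gives
\begin{gather*}
\partial_{\ell_i}\mathcal L=P_i,\qquad\partial_{\vartheta_i'}\mathcal L=I_i,\qquad\nabla^\perp_{y_k}\mathcal L=\frac cNy_k',\\
\partial_{h_i}\mathcal L=-\int v_i^\perp d\nu_i,\qquad
\partial_{\vartheta_i}\mathcal L=\ell_i\cdot P_i^\perp-\int v_i\cdot(x-h_i)\,d\nu_i .
\end{gather*}
Let $\nu^0$ be the part of $\sum\nu_i$ which is linear in the velocities. It has mass zero on each solid and generates the potential flow $u^0=K*\nu^0$. By \eqref{bc}, the quadratic part of $\mathcal L$ is
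\[
\mathcal T-\frac12\iint G\,d\nu^0d\nu^0=\mathcal T+\frac12\int_{\R^2}|u^0|^2=\frac1{2N}\sum_i(|\ell_i|^2+s_i^2)+\frac12\int_\cF|u^0|^2 .
\]
This proves the first assertion.

The Legendre transform $\sum(P_i\cdot\ell_i+I_i\vartheta_i')-\mathcal L$ is $H$. So the equations of motion are
\[
h_i'=\partial_{P_i}H,\quad\vartheta_i'=\partial_{I_i}H,\quad
P_i'=-\partial_{h_i}H+\tfrac1N(\partial_{P_i}H)^\perp,\quad I_i'=-\partial_{\vartheta_i}H,\quad
\tfrac cNy_k'=-\nabla_{y_k}^\perp H .
\]
This field is divergence free and annihilates $H$. If $c=0$, the last equation is replaced by $y_k'=u_N(y_k)$. Then $u_N$ and $H$ do not depend on the $y_k$, and the conclusion is the same.
\end{proof}

\subsection{Admissible configurations}

We denote the $2N$ centers by $p_\alpha$, with $p_i=x_i$ and $p_{N+k}=y_k$. We put $c_i=1$, $c_{N+k}=c$ and $d_{\alpha\beta}=|p_\alpha-p_\beta|$. Let
\[
\Lambda=(N^2\eps)^{-1/4}\longrightarrow\infty .
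\]
The open set $\cQ$ of \emph{admissible states} consists of those in which the vortices are distinct and, for every solid $i$:
\begin{itemize}
\item[(a)] $d_{i\alpha}>\Lambda\eps$ for all $\alpha\neq i$;
\item[(b)] at most one $\alpha\neq i$ satisfies $d_{i\alpha}\leq\Lambda N\eps$;
\item[(c)] $|\ell_i|+|s_i|<N$.
\end{itemize}
Conditions (a) and (b) give
\begin{equation}\label{sumd}
\sum_{\alpha\neq i}\frac\eps{d_{i\alpha}}\leq\frac3\Lambda .
\end{equation}
We also set
\[
V_\alpha=\frac1N\sum_{\beta\neq\alpha}c_\beta K(p_\alpha-p_\beta),\qquad
\fe_\alpha=\eps+\frac\eps N\sum_{\beta\neq\alpha}d_{\alpha\beta}^{-2}\,\one_{d_{\alpha\beta}>\Lambda\eps},
\]
\[
H_0=\frac12\sum_i|\xi_i|^2-\frac1{2N}\sum_{\alpha\neq\beta}c_\alpha c_\beta G(p_\alpha-p_\beta).
\]

\begin{Proposition}\label{Pro:NF}
On $\cQ$ we have $|\nu_i|(\R^2)\leq C/N$ and
\begin{gather}
|\xi_i-\ell_i|+|a_i-s_i|\leq C\eps,\qquad1\leq\det(\mathrm{Id}+N\mathcal M_a)\leq2,\label{change}\\
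x_i'=\xi_i+O(\eps),\qquad\xi_i'=(\xi_i-V_i)^\perp+O(\fe_i),\qquad y_k'=V_{N+k}+O(\fe_{N+k}),\label{points}\\
NH=\frac12\sum_ia_i^2+H_0-\frac{\log\eps}{4\pi}+O(1).\label{energy}
\end{gather}
\end{Proposition}

\begin{proof}
We use a classical fact on single layers. Given $\phi\in H^1(\partial\cS)$ and $m\in\R$, there is a unique $\sigma\in L^2(\partial\cS)$ of mass $m$ such that $G*\sigma-\phi$ is constant on $\partial\cS$. Its norm is at most $C(|m|+\|\phi'\|_{L^2})$, where $\phi'$ is the tangential derivative. Let $\sigma_*$ correspond to $m=1$ and $\phi=0$.

Let $\hat\nu_i$ be the image of $\nu_i$ under $x\mapsto\Rot(-\vartheta_i)(x-h_i)/\eps$. It is the sum of $2\eps s_i\one_\cS$ and of a layer. We measure these two parts in $L^\infty(\cS)$ and $L^2(\partial\cS)$ respectively. By \eqref{bc},
\begin{equation}\label{layer}
\|\hat\nu_i-\sigma_*/N\|\leq C\eps\big(|\ell_i|+|s_i|+\|v_i\|_{L^\infty(\cS_i)}\big).
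\end{equation}
Put $m_*=N\max_j\|\hat\nu_j\|$. By (a) and \eqref{sumd}, $N\eps\|v_i\|_{L^\infty(\cS_i)}\leq C(1+m_*)/\Lambda$. With (c) we get
\[
m_*\leq C+CN^2\eps+C(1+m_*)/\Lambda .
\]
Hence $m_*\leq C$, which bounds $|\nu_i|$.

The definitions of $P_i$ and $I_i$ now give
\[
|\xi_i-\ell_i|+|a_i-s_i|\leq CN\eps^2(|\ell_i|+|s_i|)+C\eps\leq C\eps .
\]
A diagonal entry of $\mathcal M_a$ is the squared $L^2$ norm of a potential flow. Such a flow minimizes this norm among divergence-free fields with the same normal trace. Cutting off the stream function of the rigid motion at distance $C\eps$ from $h_i$ provides a competitor, so the entry is at most $C\eps^2$. The determinant is thus at most $\exp(N\operatorname{tr}\mathcal M_a)\leq\exp(CN^2\eps^2)$. This proves \eqref{change}.

If $x$ and $\bar x$ belong to two different objects, one of which is a solid, then $K(x-\bar x)=K(p_\alpha-p_\beta)+O(\eps d_{\alpha\beta}^{-2})$. Inserting this in \eqref{impulse} and \eqref{euler} gives \eqref{points}.

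Finally, (c), \eqref{scaling} and \eqref{change} give $N\mathcal T=\frac12\sum(|\xi_i|^2+a_i^2)+O(1)$. Since $m_*\leq C$, each self-interaction $\iint G\,d\nu_id\nu_i$ equals $(2\pi N^2)^{-1}\log\eps+O(N^{-2})$. In the other interactions, replacing the solids by their centers changes $NH$ by at most $CN^{-1}\sum_i\sum_{\alpha\neq i}\eps/d_{i\alpha}\leq C$. This proves \eqref{energy}.
\end{proof}

We rewrite \eqref{points} as the normal form
\begin{equation}\label{NF}
\zeta_i'=B(\zeta_i)+\frac1N\sum_{j\neq i}\tilde b(\zeta_i,\zeta_j)+e_i,\qquad
|e_i|\leq\frac CN\Big(1+\frac1{|x_i-y_i|}\Big)+C(\fe_i+\fe_{N+i}).
\end{equation}
The $x$-component of $e_i$ is $O(\eps)$.

\subsection{A vortex near a solid}

Close to a solid, a vortex moves very fast along curves which are not circles. We therefore measure its distance to the solid by the Kirchhoff--Routh function \cite{Lin}.

\begin{Lemma}\label{Lem:Routh}
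There is a smooth function $\Psi$ on $\R^2\setminus\cS$, with $2\pi\Psi(Y)=\log|Y|+o(1)$ at infinity, such that $Y_{ik}=\Rot(-\vartheta_i)(y_k-x_i)/\eps$ satisfies on $\cQ$
\[
\Big|\frac d{dt}\Psi(Y_{ik})\Big|\leq\frac C\eps\Sigma_{ik},\qquad
\Sigma_{ik}:=|\ell_i|+|s_i|+\frac1N\sum_{\alpha\neq i,N+k}\big(d_{i\alpha}^{-1}+d_{N+k,\alpha}^{-1}\big).
\]
\end{Lemma}

\begin{proof}
Let $\sigma_Y$ be the layer of mass zero such that $G*\sigma_Y+G(\cdot-Y)$ is constant on $\partial\cS$. Set
\[
\Psi(Y)=(G*\sigma_*)(Y)+\frac c2(G*\sigma_Y)(Y).
\]
The quantity $(G*\sigma_Y)(\bar Y)=-\iint G\,d\sigma_Yd\sigma_{\bar Y}$ is symmetric in $(Y,\bar Y)$. Hence $\nabla^\perp\Psi(Y)=K*(\sigma_*+c\sigma_Y)(Y)$. For large $Y$ we have $\|\sigma_Y\|\leq C/|Y|$. This gives the behavior of $\Psi$ at infinity, and $|\nabla\Psi|\leq C/|Y|$ there.

Take $Y=Y_{ik}$. Separating the contribution of the $k$-th vortex in the proof of \eqref{layer}, we find $\|\hat\nu_i-(\sigma_*+c\sigma_Y)/N\|\leq C\eps\Sigma_{ik}$. Therefore
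\[
\frac{dY}{dt}=\frac1{N\eps^2}\nabla^\perp\Psi(Y)-\frac{s_i}\eps Y^\perp+O(\Sigma_{ik}/\eps).
\]
The first term is orthogonal to $\nabla\Psi$, and the result follows.
\end{proof}

\section{First \textit{a priori} estimates}\label{Sec:APE}

\subsection{The likelihood ratio}

Consider the probability density
\[
q_t(X)=\prod_iF_t(\zeta_i)\,(2\pi)^{-3/2}e^{-a_i^2/2}.
\]
The associated expectation is denoted by $\E_t$, and the norms $\|\cdot\|_p$ refer to it. By assumption $X^\flat(0)$ has density $q_0$.

Let $T_*$ be the supremum of the times $t\leq T$ such that the solution exists and stays in $\cQ$ on $[0,t]$. We set $T_*=0$ if the initial state is not in $\cQ$. For $t<T_*$ and $M\geq1$ define
\[
L(t)=\log q_0(X^\flat(0))-\log q_t(X(t)),\qquad T^M=\min\big(T_*,\ \inf\{t<T_*:\ L(t)\geq M\}\big).
\]

\begin{Lemma}\label{Lem:transfer}
For every measurable $\Phi\geq0$ and every $t\leq T$,
\[
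\bE\big[\Phi(X(t))\one_{t<T^M}\big]\leq e^M\,\E_t[\Phi\one_\cQ].
\]
\end{Lemma}

\begin{proof}
The Jacobian of $X^\flat\mapsto X$ is at least $1$, so the density of $X(0)$ is at most $q_0(X^\flat(0))$. On $\{t<T^M\}$ this equals $e^{L(t)}q_t(X(t))\leq e^Mq_t(X(t))$. On that set the map $X(0)\mapsto X(t)$ is injective, takes values in $\cQ$, and preserves Lebesgue measure by Lemma~\ref{Lem:Liouville}. A change of variables concludes.
\end{proof}

For a function $\Phi(t,X)$, we write $\Phi'$ for its derivative along the motion, which is again a function of $(t,X)$. Such derivatives, and the $e_i$, are set to zero outside $\cQ$.

We call a function \emph{negligible} if its $L^1(q_t)$ norm on $\cQ$ tends to $0$ as $N\to\infty$, uniformly in $t$. If $\Phi$ is negligible, Lemma~\ref{Lem:transfer} gives $\bE\int_0^{T^M}|\Phi|\,dt\to0$ for every fixed $M$.

Under $q_t$ the $2N$ centers are independent. Their densities are bounded, even with polynomial weights. Hence
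\begin{equation}\label{ebounds}
\E_t[W(\zeta_i)\fe_\alpha]\leq C\eps|\log\eps|=o(1/N),\qquad\|\fe_\alpha\|_{4/3}\leq C\eps^{1/2},\qquad\|e_i\|_{4/3}\leq C/N .
\end{equation}

\subsection{Absence of collisions}

We estimate the flux through the boundary of $\cQ$, in the spirit of the non-collapse argument for point vortices in \cite{DP}.

\begin{Proposition}\label{Pro:nocoll}
For every fixed $M$, $\bP(T^M=T_*<T)\to0$.
\end{Proposition}

\begin{proof}
\textbf{Step 1.} By the law of large numbers, the event $\mathcal E^0_N=\{-\log q_0(X^\flat(0))\leq CN\}$ has probability tending to $1$ for a suitable $C$. On this event, \eqref{gauss} gives
\begin{equation}\label{moment}
\sum_i\big(|\zeta_i(t)|^2+a_i(t)^2\big)\leq CN\qquad\text{for }t<T^M .
\end{equation}
So the state stays bounded, and $|\ell_i|+|s_i|\leq C\sqrt N$.

\textbf{Step 2.} Let $\Phi_0=\sum_{k\neq l}\log^+(1/|y_k-y_l|)$. The mutual interaction of two vortices does not change their distance. Hence $|\Phi_0'|$ is bounded by a finite sum of terms $Cd_{\alpha\beta}^{-1}d_{\alpha\gamma}^{-1}$ with distinct indices, and these are integrable. By Lemma~\ref{Lem:transfer}, $\Phi_0$ is almost surely bounded on $[0,T^M)$.

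Suppose that $0<T^M=T_*<T$ and that $\mathcal E_N^0$ holds. By these two steps, almost surely the solution extends beyond $T_*$, and (a) or (b) fails at time $T_*$.

\textbf{Step 3.} Put $d=\Lambda N\eps$ and
\[
\Phi_1=\sum_{i\neq j}\chi\Big(\frac{d_{ij}}{\Lambda\eps}\Big),\qquad
\Phi_2=\sum_{i,k}\chi\big(2\pi\Psi(Y_{ik})-\log\Lambda\big),\qquad
\Phi_3=\sum_{i,\alpha,\beta\text{ distinct}}\chi\Big(\frac{d_{i\alpha}}d\Big)\chi\Big(\frac{d_{i\beta}}d\Big).
\]
If (a) or (b) fails at time $T_*$, one of these functions is at least $1$ at that time. A term of $\Phi_2$ vanishes unless $|x_i-y_k|\leq e^3\Lambda\eps$. Since $N^2(\Lambda\eps)^2+N^3d^4\to0$, with probability tending to $1$ the initial state is in $\cQ$ and the three functions vanish initially.

On $\cQ$ we have $|\ell_i|+|s_i|\leq|\xi_i|+|a_i|+1$ and $|y_k'|\leq CN^{-1}\sum_{\beta\neq N+k} d_{N+k,\beta}^{-1}$. Using Lemma~\ref{Lem:Routh} for $\Phi_2$, we obtain
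\[
\E_t|\Phi_1'|\leq CN^2\Lambda\eps,\qquad\E_t|\Phi_2'|\leq CN^2\Lambda^2\eps,\qquad
\E_t|\Phi_3'|\leq C\frac{N^3}d\Big(d^4+\frac{d^3}N\Big).
\]
Now $N^2\Lambda^2\eps=\Lambda^{-2}$ and $Nd=\Lambda^{-3}$, so the three derivatives are negligible. Markov's inequality concludes.
\end{proof}

On $\{T_*>0\}$, whose probability tends to $1$, \eqref{gauss} and \eqref{change} give $|L(0)|\leq C\eps\sum_i(1+|Z_i(0)|+|s_i(0)|)$. Thus
\begin{equation}\label{L0}
L(0)\longrightarrow0\quad\text{in probability.}
\end{equation}

\subsection{Evolution of the likelihood ratio}

Define
\[
\varphi(\zeta,\bar\zeta)=-\nabla\log F_t(\zeta)\cdot b(\zeta,\bar\zeta).
\]
Since $b$ is divergence free, $E_1\varphi=0$. Hence $\Pi\varphi=-\nabla\log F_t\cdot\tilde b$.

\begin{Lemma}\label{Lem:dL}
There is a negligible $\mathfrak n\geq0$ such that, for $0\leq s\leq t<T_*$,
\[
L(t)-L(s)\leq C+\int_s^t\big(U[\varphi]+\mathfrak n\big).
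\]
\end{Lemma}

\begin{proof}
By \eqref{NF}, the derivative of $-\sum\log F_t(\zeta_i)$ is $U[\varphi]-\sum\nabla\log F_t(\zeta_i)\cdot e_i$. The last sum is bounded in absolute value by
\[
\frac CN\sum_i\langle\zeta_i\rangle\big(1+|x_i-y_i|^{-1}\big)+C\sum_i\langle\zeta_i\rangle(\fe_i+\fe_{N+i}).
\]
The first term has a bounded mean, and its deviation from the mean is negligible by Lemma~\ref{Lem:U}(i) with $k=1$ and $p=5/3$. The second term is negligible by \eqref{ebounds}.

It remains to treat $\frac12\sum a_i^2$. By \eqref{energy} and the conservation of $H$, its increment is at most $C+\int_s^t|H_0'|$. The function $H_0$ is conserved by \eqref{points} without its error terms. Therefore
\[
|H_0'|\leq C\sum_i|\xi_i|\fe_i+C\sum_\alpha|V_\alpha|\fe_\alpha .
\]
Expand $|V_\alpha|\fe_\alpha$. The terms in which both factors involve the same $\beta$ have a total expectation at most
\[
\frac{C\eps}N\int_{|x|>\Lambda\eps}|x|^{-3}dx\leq\frac C{N\Lambda}.
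\]
The other terms contribute at most $C\eps|\log\eps|$. Hence $\E_t|H_0'|\leq C(\Lambda^{-1}+N\eps|\log\eps|)\to0$.
\end{proof}

\section{Estimates on the interactions}\label{Sec:Scales}

Exchanging the variables in some terms of $\varphi$, we get
\[
U[\varphi]=U\big[\varphi_0+A_1\cdot K(\eta_1)+A_2\cdot K(\eta_2)\big],
\]
where
\begin{gather*}
\varphi_0=-\tfrac c2\big(\nabla\log g(y)-\nabla\log g(\bar y)\big)\cdot K(y-\bar y),\\
\eta_1=x-\bar x,\quad A_1=-(\nabla_\xi\log f(z))^\perp,\qquad
\eta_2=x-\bar y,\quad A_2=cA_1+\nabla\log g(\bar y).
\end{gather*}
By \eqref{gauss}, $|\varphi_0|\leq W$. Let $\cD=\partial_t+B(\zeta)\cdot\nabla_\zeta+B(\bar\zeta)\cdot\nabla_{\bar\zeta}$. This operator commutes with $\Pi$, because $F$ is transported by $B$. The relative velocities are
\[
w_1=\cD\eta_1=\xi-\bar\xi,\qquad w_2=\cD\eta_2=\xi-u(\bar y).
\]
By Lemma~\ref{Lem:limit}, $A_m$, $w_m$ and their first derivatives in $(t,\zeta,\bar\zeta)$ are bounded by $W$.

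Fix a large $R$. Put $K^{\leq r}=K\chi(|\cdot|/r)$, $r_1=N^{-2}$ and $r_2=R/N$. We split the kernel into
\begin{gather*}
\varphi^{\rm far}=\varphi_0+\sum_{m=1,2}A_m\cdot(K-K^{\leq1/R})(\eta_m),\\
\varphi_m^{\rm mid}=A_m\cdot(K^{\leq1/R}-K^{\leq r_m})(\eta_m),\qquad
\varphi_m^{\rm near}=A_m\cdot K^{\leq r_m}(\eta_m),\qquad m=1,2.
\end{gather*}
We have
\begin{equation}\label{far}
|\varphi^{\rm far}|\leq W\fK,\qquad\|\varphi^{\rm far}\|_2^2\leq C\log R .
\end{equation}
Also $\|U[\varphi_1^{\rm near}]\|_1\leq CNr_1$, so this term is negligible. We now study the remaining terms.

\subsection{Intermediate distances}

\begin{Proposition}\label{Pro:mid}
For $m=1,2$,
\[
\bE\sup_{t<T^M}\Big|\int_0^tU[\varphi_m^{\rm mid}]\Big|\leq Ce^MR^{-1/20}.
\]
\end{Proposition}

\begin{proof}
We drop the index $m$ from $A,\eta,w$. Join $r_m$ to $1/R$ by a geometric sequence with ratio in $[2,4]$. This writes $K^{\leq1/R}-K^{\leq r_m}$ as a telescopic sum of smooth kernels $K_r$, with
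\[
r_m\leq r\leq1/R,\qquad|K_r|+r|\nabla K_r|\leq Cr^{-1}\one_{|\cdot|\leq2r}.
\]
For each $r$ set
\[
\lambda=\begin{cases}1/r&(m=1),\\ \min(1/r,Nr)&(m=2),\end{cases}\qquad
\kappa=\lambda^{1/10},\qquad\tau=\kappa r,\qquad
\mu=\begin{cases}\kappa^2r&(m=1),\\ \kappa&(m=2).\end{cases}
\]
Then $\lambda\geq R$, $\tau\leq\lambda^{-9/10}$ and $\sum_r\lambda^{-1/20}\leq CR^{-1/20}$. So it suffices to prove that $U_r=U[A\cdot K_r(\eta)]$ satisfies
\begin{equation}\label{goal}
\bE\sup_{t<T^M}\Big|\int_0^tU_r\Big|\leq Ce^M\lambda^{-1/20}.
\end{equation}

\textbf{Step 1. A corrector.} Define
\[
\Gamma=-A\cdot\int_0^\tau\Big(1-\frac s\tau\Big)K_r(\eta+sw)\,ds,\qquad Q=U[\Gamma],\qquad
\Theta(\zeta,\bar\zeta)=\Pi\Gamma(\zeta,\bar\zeta)+\Pi\Gamma(\bar\zeta,\zeta).
\]
Gradients of $\Theta$ are taken in its first variable. Thus $\nabla_{\zeta_i}Q=\frac1N\sum_{j\neq i}\nabla\Theta(\zeta_i,\zeta_j)$ and $E_2\nabla\Theta=0$.

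Fix $s\leq\tau$ and one of the two particles. The set where $|\eta+sw|\leq2r$ has $WF_t$-measure at most $Cr^2$ in the other particle. Indeed, $\eta+sw$ is an isometric function of the relevant position, except when $m=2$ and we integrate in $\bar y$. In that case we use that $\bar y\mapsto\bar y+su(\bar y)$ is bi-Lipschitz, since $\tau\|\nabla u\|_\infty\leq1/2$ for $R$ large.

Minkowski's inequality then gives, for $1\leq p<\infty$,
\begin{equation}\label{Theta}
\|\Gamma\|_p+\|\Theta\|_p+r\|\nabla\Theta\|_p\leq C\tau r^{2/p-1},\qquad
\big(E_2|\nabla_{\xi,y}\Theta|^p\big)^{1/p}\leq W(\zeta)\,\mu\,r^{2/p-1}.
\end{equation}
For $m=1$ the second bound uses that the derivatives in $(\xi,y)$ do not act on $\eta$. They fall on $K_r$ only through $sw$, which gains a factor $s$.

An integration by parts in $s$ gives
\[
\cD\Gamma-A\cdot K_r(\eta)=-\frac A\tau\cdot\int_0^\tau K_r\,ds
-\int_0^\tau\Big(1-\frac s\tau\Big)\big(\cD A\cdot K_r+sA\cdot(\cD w\cdot\nabla)K_r\big)\,ds,
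\]
where $K_r$ is evaluated at $\eta+sw$ in the integrals. The last integral has $L^2$ norm at most $C(\tau+\tau^2/r)$.

The average $\tau^{-1}\int_0^\tau|K_r(\eta+sw)|\,ds$ is at most $C/(\tau|w|)$, and its integral in $\eta$ is at most $Cr$. Under the measure $|A|^2F_t\otimes F_t$, the pair $(\eta,w)$ has a density bounded by $C\langle w\rangle^{-3}$. So the first term on the right has squared $L^2$ norm at most $Cr/\tau$. Altogether
\begin{equation}\label{homol}
\|U[\cD\Gamma]-U_r\|_2\leq C(\kappa^{-1/2}+\kappa^2r)\leq C\lambda^{-1/20}.
\end{equation}

\textbf{Step 2. Its derivative along the motion.} By \eqref{NF}, on $\cQ$,
\begin{equation}\label{dQ}
Q'=U[\cD\Gamma]+\frac1{N^2}\sum_{i,j,l\text{ distinct}}J_3(\zeta_i,\zeta_j,\zeta_l)+\frac1{N^2}\sum_{i\neq j}J_2(\zeta_i,\zeta_j)+\sum_ie_i\cdot\nabla_{\zeta_i}Q,
\end{equation}
where
\[
J_3(\zeta_1,\zeta_2,\zeta_3)=\tilde b(\zeta_1,\zeta_3)\cdot\nabla\Theta(\zeta_1,\zeta_2),\qquad J_2(\zeta_1,\zeta_2)=J_3(\zeta_1,\zeta_2,\zeta_2).
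\]
Only $\nabla_{\xi,y}\Theta$ appears in these kernels. Since $\tilde b$ is divergence free,
\begin{equation}\label{ibp}
E_1J_3=E_1\big[\Pi\varphi(\zeta_1,\zeta_3)\,\Theta(\zeta_1,\zeta_2)\big],\qquad E_1J_2=E_1\big[(\Pi\varphi)\,\Theta\big].
\end{equation}
We bound the last three terms of \eqref{dQ} in $L^1(q_t)$, using Lemma~\ref{Lem:U} and \eqref{Theta}.

\emph{The triple sum.} As $E_2J_3=E_3J_3=0$, we have $J_3=\Pi J_3+E_1J_3$. Since $\|J_3\|_{5/3}\leq C\mu r^{1/5}$, the first part contributes at most $C\mu N^{-1/5}r^{1/5}$. The second part contributes $\frac{N-2}NU[E_1J_3]$. By \eqref{ibp} and Lemma~\ref{Lem:U}(ii), $\|E_1J_3\|_2\leq C\|\Theta\|_2\leq C\tau$.

\emph{The double sum.} Write $J_2=\Pi J_2+(I-E_1)E_2J_2+E_1J_2$. H\"older's inequality with exponents $5/3$ and $5/2$, together with \eqref{ibp}, gives
\[
\|E_1J_2\|_1\leq C\tau r^{-1/5},\qquad|E_2J_2|\leq W\mu r^{-1/5}.
\]
Next, $|\tilde b|\leq C/r+C\fK_r$, where $\fK_r$ is the sum of the four singular terms of $\fK$, each restricted to distances below $r$. We have $(E_2\fK_r^{9/5})^{5/9}\leq Cr^{1/9}$. H\"older's inequality with $\frac35=\frac59+\frac2{45}$ yields
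\[
\|J_2\|_{5/3}\leq C\mu r^{-4/5}.
\]
So the double sum contributes at most $C\big(\mu(Nr)^{-4/5}+\mu N^{-2/5}r^{-1/5}+\tau r^{-1/5}\big)$.

\emph{The errors.} The $x$-components contribute at most $CN\eps\|\nabla\Theta\|_1\leq C\tau$. Given $\zeta_i$, the vector $\nabla_{\xi_i,y_i}Q$ is a sum of independent centered variables divided by $N$. Expanding its fourth moment gives $\|\nabla_{\xi_i,y_i}Q\|_4\leq CN^{-1/2}\mu r^{-1/2}$. By \eqref{ebounds}, the other components contribute at most $C\mu(Nr)^{-1/2}$.

\emph{Collecting the bounds.} We have $\tau\leq\tau r^{-1/5}\leq\lambda^{-7/10}$. The remaining quantity is
\[
\mu\big((Nr)^{-4/5}+(Nr)^{-1/2}+N^{-2/5}r^{-1/5}+N^{-1/5}r^{1/5}\big).
\]
For $m=2$ it is at most $4\kappa\lambda^{-1/5}=4\lambda^{-1/10}$. For $m=1$ we have $\mu=r^{4/5}$ and $N^{-1}\leq r^{1/2}$, so it is at most $4r^{2/5}$. With \eqref{homol}, we conclude that
\begin{equation}\label{rem}
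\E_t\big[|Q'-U_r|\one_\cQ\big]\leq C\lambda^{-1/20}.
\end{equation}

\textbf{Step 3. A bound uniform in time.} We have $\|Q\|_2\leq C\tau$ and $\|U_r\|_2\leq C$. The derivative of $(|Q|-\sqrt\tau)_+$ is at most $\tau^{-1/2}|Q||U_r|+|Q'-U_r|$. Lemma~\ref{Lem:transfer}, used also at $t=0$, gives
\[
\bE\sup_{t<T^M}|Q|\leq Ce^M\big(\sqrt\tau+\lambda^{-1/20}\big).
\]
Since $\int_0^tU_r=Q(t)-Q(0)-\int_0^t(Q'-U_r)$, this bound and \eqref{rem} prove \eqref{goal}.
\end{proof}

\subsection{A solid and a vortex at distance of order $1/N$}

\begin{Proposition}\label{Pro:near}
On $\cQ$ we have $U[\varphi_2^{\rm near}]\leq Q_0'+S+\mathfrak n$, where $\mathfrak n$ is negligible and:
\begin{itemize}
\item[(i)] $\bE\sup_{t<T^M}(|Q_0|-1)_+\to0$;
\item[(ii)] $S$ is bounded in $L^2(q_t)$, uniformly in $N$ and $t$. For each $t$ it converges in law under $q_t$ to a variable whose Laplace transform on $[0,\theta_0]$ is at most $R^C$, where $\theta_0>0$ does not depend on $R$ or $t$.
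\end{itemize}
\end{Proposition}

\begin{proof}
Write $z_i=(x_i,\xi_i)$, $\eta_{ij}=x_i-y_j$ and $A_{ij}=A_2(\zeta_i,\zeta_j)$. Sums run over $i\neq j$. For fixed $R$, weighted counts such as $\sum W(z_i)\one_{N|\eta_{ij}|\leq2R}$ are bounded in $L^2(q_t)$. Indeed, one pair is this close with probability $O(N^{-2})$, and two different pairs are with probability $O(N^{-4})$.

\textbf{Step 1.} Since $K$ is odd, \eqref{gauss} gives $|E_1\varphi_2^{\rm near}|+|E_2\varphi_2^{\rm near}|\leq WR^2/N^2$. Hence, up to a negligible term,
\[
U[\varphi_2^{\rm near}]=\sum A_{ij}\cdot K(N\eta_{ij})\,\chi(N|\eta_{ij}|/R).
\]
We remove the singularity by using the rotation of the vortex around the solid. Set
\[
Q_0=\sum A_{ij}\cdot\eta_{ij}\,\chi(N|\eta_{ij}|),\qquad\mathcal N=\sum\langle z_i\rangle^2\one_{N|\eta_{ij}|\leq2}.
\]
By \eqref{points},
\[
\eta_{ij}'=K(N\eta_{ij})+\big(\xi_i-u(y_j)\big)+\big(u(y_j)-V_{N+j}^{(i)}\big)+O(\fe_{N+j}),
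\]
where $V^{(i)}_{N+j}$ is $V_{N+j}$ without the term of the $i$-th solid. We examine the contributions to $Q_0'$.
\begin{itemize}
\item[--] The first term is orthogonal to $\eta_{ij}$, so it does not act on the cutoff.
\item[--] The second term contributes $O(\mathcal N)$, because $|A_{ij}|\leq C\langle z_i\rangle$ when $|\eta_{ij}|\leq1$.
\item[--] Given $(z_i,y_j)$, the third term has mean modulus $O(N^{-2/5})$, by Lemma~\ref{Lem:U}(i) with $k=1$ and $p=5/3$. Its contribution is negligible.
\item[--] The fourth term contributes $O(N\eps|\log\eps|)$ in $L^1$.
\item[--] On the support of the cutoff, $|A_{ij}'|\leq W(z_i)\big(1+N^{-1}\sum_\beta d_{i\beta}^{-1}+N^{-1}\sum_\beta d_{N+j,\beta}^{-1}\big)$. As $|\eta_{ij}|\leq2/N$ there, this contributes $O(1/N)$ in $L^1$.
\end{itemize}
So, up to a negligible term,
\begin{equation}\label{dQ0}
Q_0'=\sum A_{ij}\cdot K(N\eta_{ij})\,\chi(N|\eta_{ij}|)+O(\mathcal N).
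\end{equation}
The remaining part of $U[\varphi_2^{\rm near}]$ has no singularity. In it we may replace $A_{ij}$ by $\bar A(z_i)=cA_1(z_i)+\nabla\log g(x_i)$, at a negligible cost. The stated inequality follows, with $S=\sum\fs(z_i,N\eta_{ij})$ and
\[
\fs(z,Y)=\bar A(z)\cdot K(Y)\big(\chi(|Y|/R)-\chi(|Y|)\big)+C\langle z\rangle^2\one_{|Y|\leq2}.
\]

\textbf{Step 2.} We prove (i). We have $\E_t|Q_0|\leq C/N$. In the sum in \eqref{dQ0}, the pairs with $N|\eta_{ij}|\leq N^{-1/4}$ contribute $O(N^{-1/4})$ in $L^1$. The other pairs contribute at most $CN^{1/4}\mathcal N$. By the Cauchy--Schwarz inequality,
\[
\E_t\big[\one_{|Q_0|>1}|Q_0'|\big]\leq CN^{1/4}N^{-1/2}+o(1)\longrightarrow0 .
\]
This bounds the derivative of $(|Q_0|-1)_+$, and Lemma~\ref{Lem:transfer} gives (i).

\textbf{Step 3.} We prove (ii). The $L^2$ bound follows from the remark on weighted counts. Adding the terms $i=j$ changes $S$ only on an event of probability $O(R^2/N)$. After this, given the $z_i$, the variable $S$ is a sum over $j$ of independent identically distributed terms. Its conditional characteristic function is $(1+m_N/N)^N$, with
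\[
m_N=N\int\Big(\exp\Big(\mathrm i\theta\sum_i\fs(z_i,N(x_i-y))\Big)-1\Big)g(y)\,dy .
\]
Let $k(y)$ be the number of $x_i$ within distance $2R/N$ of $y$. The bracket differs from $\sum_i(e^{\mathrm i\theta\fs(z_i,N(x_i-y))}-1)$ by at most $3k(k-1)$, whose mean is $O(R^4/N^2)$. Change variables to $Y=N(x_i-y)$ and apply the law of large numbers. We get
\[
m_N\longrightarrow\iint(e^{\mathrm i\theta\fs(z,Y)}-1)f(z)g(x)\,dz\,dY\quad\text{in probability.}
\]
So $S$ converges in law to a compound Poisson variable, whose Laplace transform is
\[
\exp\iint(e^{\theta\fs}-1)f(z)g(x)\,dz\,dY .
\]
Now $|\fs|\leq C\langle z\rangle^2\langle Y\rangle^{-1}\one_{|Y|\leq2R}$, and $\int\fs\,dY\leq C\langle z\rangle^2$ because $K$ is odd. We use $e^s-1\leq s+s^2e^{|s|}$ and the Gaussian decay of $f$. For $\theta\geq0$ small, independently of $R$, the exponent is at most $C\log R$.
\end{proof}

\section{Estimate of the likelihood ratio}\label{Sec:L}

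\begin{Proposition}\label{Pro:main}
$\displaystyle\lim_{M\to\infty}\liminf_{N\to\infty}\bP(T^M=T)=1$.
\end{Proposition}

\begin{proof}
\textbf{Step 1.} Let $M$ be large and take $R=e^{40M}$. Let $\mathcal Y$ be either $U[\varphi^{\rm far}]$ or $S$. By \eqref{far}, Lemma~\ref{Lem:U} and Proposition~\ref{Pro:near}, $\mathcal Y$ is bounded in $L^2(q_t)$ and converges in law. The Laplace transform of the limit at some fixed $\theta_0>0$ is at most $e^{CM}$. By uniform integrability,
\[
\lim_{N\to\infty}\E_t(\mathcal Y-C_1M)_+\leq\theta_0^{-1}e^{CM-\theta_0C_1M}\leq e^{-2M},
\]
where $C_1$ is a large constant independent of $M$ and $t$. Lemma~\ref{Lem:transfer} and dominated convergence in $t$ give
\[
\limsup_{N\to\infty}\bE\int_0^{T^M}(\mathcal Y-C_1M)_+\,dt\leq Te^{-M}.
\]
We insert this bound and Propositions~\ref{Pro:mid} and \ref{Pro:near} in Lemma~\ref{Lem:dL}, noting that $e^MR^{-1/20}=e^{-M}$. We obtain a constant $C_0$, independent of $M$, and random variables $D_M\geq0$ such that
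\begin{equation}\label{key}
L(t)-L(s)\leq C_0+C_0M(t-s)+D_M\quad\text{for }0\leq s\leq t<T^M,\qquad
\limsup_{N\to\infty}\bE D_M\leq C_0e^{-M}.
\end{equation}

\textbf{Step 2.} Fix an integer $n\geq4C_0T$. Let $M\geq4C_0+4$ be large, and put $M_k=2^kM$. Suppose that $L(0)<M$ and $T^{M_n}<T_*$. By continuity, $L(T^{M_k})=M_k$ for $0\leq k\leq n$. For some $k\geq1$ we have $T^{M_k}-T^{M_{k-1}}\leq T/n$. Then \eqref{key} at level $M_k$ gives
\[
M_k/2\leq C_0+M_k/4+D_{M_k},
\]
so $D_{M_k}\geq1$. By \eqref{L0} and Markov's inequality,
\[
\limsup_{N\to\infty}\bP(T^{M_n}<T_*)\leq nC_0e^{-M}.
\]
By Proposition~\ref{Pro:nocoll}, the same bound holds for $\bP(T^{M_n}<T)$. We conclude by letting $M\to\infty$.
\end{proof}

\section{Passage to the limit}\label{Sec:Limit}

Since $T$ is arbitrary, it suffices to prove the statements for times $t<T$. By Proposition~\ref{Pro:main}, we may fix $M$ and work on the event $\{T^M=T\}$. In particular $\bP(T_N\geq T)\to1$.

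\subsection{Proof of Theorem~\ref{Th1}}

Let $\zeta_i^\star$ be the integral curve of $B$ starting from $Z_i(0)$. By \eqref{NF}, \eqref{ebounds} and Lemma~\ref{Lem:U}(i), applied conditionally on $\zeta_i$ with $p=5/3$,
\[
\E_t\big[|\zeta_i'-B(\zeta_i)|\one_\cQ\big]\leq CN^{-2/5}.
\]
Since $B$ is Lipschitz, Gronwall's lemma, \eqref{change} and Lemma~\ref{Lem:transfer} give
\[
\bE\sup_{t<T^M}|Z_i-\zeta_i^\star|\leq Ce^MN^{-2/5}.
\]
The empirical measure of the $Z_i(0)$ converges to $F_0$ for $\mathcal W_1$, in probability. The flow of $B$ is Lipschitz, so the empirical measure of the $\zeta_i^\star(t)$ converges to $F_t$ uniformly in time. This proves the convergence of $f_N$ and $g_N$.

By Proposition~\ref{Pro:NF}, the measure $\Omega-\rho-\omega$ has mass zero and bounded total variation. Its action on $1$-Lipschitz functions is at most $C(\eps+\mathcal W_1(f_N,f)+\mathcal W_1(g_N,g))$. In $u_N-u=K*(\Omega-\rho-\omega)$, split $K$ into $K^{\leq r}$ and a Lipschitz remainder. The first kernel has $L^p$ norm at most $Cr^{2/p-1}$. Letting $N\to\infty$ and then $r\to0$ proves the convergence of $u_N$. \qed

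\subsection{Proof of Theorem~\ref{Th2}}

Take $\mathcal E_N=\{T^M=T\}\cap\mathcal E^0_N$, with $M$ so large that $\bP(\mathcal E_N)\geq1-\delta$ for large $N$. On this event, \eqref{gauss}, \eqref{change} and \eqref{moment} give
\[
|\log q_t(X(t))-\log q_t(X^\flat(t))|\leq CN\eps\leq1 .
\]
By Lemma~\ref{Lem:transfer} and the bound on the Jacobian in \eqref{change}, the law of $X^\flat(t)$ restricted to $\mathcal E_N$ has a density at most $2e^{M+1}q_t$. Integrating in the variables $(\vartheta_i,s_i)$ gives \eqref{domination}.

Now let $\mathcal A_N\subset\R^{6k}$ be any Borel sets. Form $\lfloor N/k\rfloor$ disjoint blocks of $k$ particles, and consider the proportion of blocks which lie in $\mathcal A_N$. For independent particles, its difference with $\int_{\mathcal A_N}F_t^{\otimes k}$ tends to $0$ in probability, by Chebyshev's inequality. By \eqref{domination} the same holds for the $Z_i(t)$. Taking expectations and using exchangeability, we get
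\[
\bP\big((Z_1,\dots,Z_k)(t)\in\mathcal A_N\big)-\int_{\mathcal A_N}F_t^{\otimes k}\longrightarrow0 .
\]
Since the sets $\mathcal A_N$ are arbitrary, this is convergence in total variation. \qed

\subsection{Proof of Theorem~\ref{Th3}}

An integration by parts gives
\[
\Xi_s(p)=-\int K(y-p)\cdot\nabla g\;\psi_s\,dy+\int K(x-p)^\perp\cdot\nabla_\xi f\;\phi_s\,dx\,d\xi .
\]
By \eqref{gauss}, $\|\Xi_s\|_{C^1_b}\leq C(\|\phi_s\|_{C^1_b}+\|\psi_s\|_{C^1_b})$. Picard iteration along characteristics thus gives a unique solution of \eqref{dual} which is bounded in $C^1_b$.

Set $\Phi_s(\zeta)=\phi_s(z)+\psi_s(y)$ and $J_s(\zeta,\bar\zeta)=b(\zeta,\bar\zeta)\cdot\nabla\Phi_s(\zeta)$. Then \eqref{dual} reads $(\partial_s+B\cdot\nabla)\Phi_s=-E_1J_s$. Moreover $\tilde b\cdot\nabla\Phi_s=\Pi J_s+(I-E_2)E_1J_s$. Hence \eqref{NF} gives, on $\cQ$,
\[
\frac d{ds}\sum_i\big(\Phi_s(\zeta_i)-\langle F_s,\Phi_s\rangle\big)
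=U[J_s]-\frac1N\sum_j(I-E_2)E_1J_s(\zeta_j)+\sum_ie_i\cdot\nabla\Phi_s(\zeta_i).
\]
By Lemma~\ref{Lem:U}(i) with $p=5/3$, and by \eqref{ebounds}, the right-hand side is $O(N^{1/5})$ in $L^1(q_s)$. After division by $\sqrt N$ it is negligible.

Replacing $\zeta_i$ by $Z_i$ changes the normalized sum by $O(\sqrt N\eps)$. So the variable in Theorem~\ref{Th3} differs from
\[
\frac1{\sqrt N}\sum_i\big(\Phi_0(Z_i(0))-\langle F_0,\Phi_0\rangle\big)
\]
by a quantity which tends to $0$ in probability. The $Z_i(0)$ are independent with law $f_0\otimes g_0$, and the central limit theorem ends the proof. \qed

\end{document}
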